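\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The optimal exponent for the density of\\ Ruelle resonances of Anosov flows}
\author{Claude}
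\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a smooth Anosov vector field on a compact manifold of dimension $n$, we show that the number of Ruelle resonances with $|\Re\lambda-\alpha|\le1$ and $\Im\lambda>-\beta$ is $O(\alpha^{n-2+\eps})$ for all $\beta,\eps>0$. More precisely, $n-2$ can be replaced by a Lyapunov dimension of the flow. We also show that in no dimension does a smaller exponent hold for all flows. Consequently the bound expected by Faure and Sj\"ostrand holds up to a factor $\alpha^{\eps}$ for $n=3$, and is false for every $n\ge4$.
\end{abstract}

\tableofcontents

\section{Introduction}

An Anosov flow separates nearby trajectories exponentially fast, but it transports smooth densities in a regular way. The long time behavior of this linear evolution is encoded in a discrete set of complex numbers, the Ruelle resonances \cite{Po,Ru}. If $V$ is the generator of the flow, they are the eigenvalues of $\hH=-iV$ in anisotropic spaces of distributions. Such spaces were introduced for maps by Blank, Keller and Liverani \cite{BKL}, and the discrete spectrum for flows was obtained by Butterley and Liverani \cite{BL} and by Faure and Sj\"ostrand \cite{FS}. This paper is about the number $\cN_\beta(I)$ of resonances, counted with multiplicity, with $\Re\lambda\in I$ and $\Im\lambda>-\beta$.

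On a manifold of dimension $n$, Faure and Sj\"ostrand proved that
\[
\cN_\beta([\alpha-\sqrt\alpha,\alpha+\sqrt\alpha])=o(\alpha^{n-1/2}),\qquad\alpha\to+\infty .
\]
In the remarks following their theorem they stated the expectation that the bound $O(\alpha^{n/2})$, known for hyperbolic surfaces, holds for all Anosov flows. For contact flows this was confirmed by Datchev, Dyatlov and Zworski \cite{DDZ}, who obtained $O(\alpha^{(n-1)/2})$ in intervals of length one. For general flows the best bound is due to Faure and Tsujii \cite{FT}. It is $O(\alpha^{(n-1)/(1+\beta_0)})$ in intervals of length one, where $\beta_0$ is the H\"older exponent of $E_u\oplus E_s$. This exponent tends to $n-1$ as $\beta_0\to0$, and to our knowledge no exponent below $n-1$ was known to hold for all flows.

Fewer lower bounds are known. The density $\alpha^{(n-1)/2}$ is reached in constant curvature \cite{DFG} and for contact flows with a band structure \cite{FTband}. For every Anosov flow and $\delta<1$, Jin and Zworski \cite{JZ} showed that $\cN_\beta([-\alpha,\alpha])$ is not $O(\alpha^\delta)$ when $\beta$ is large.

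\paragraph{The optimal exponent:}
We prove that $\cN_\beta([\alpha-1,\alpha+1])=O(\alpha^{\nu_V+\eps})$, where $\nu_V$ is a Lyapunov dimension which never exceeds $n-2$ (Theorem \ref{thm:upper}). For $n\ge4$ and $\eps>0$ we construct a volume preserving Anosov flow with $\cN_\beta([\alpha,2\alpha])\ge\alpha^{n-1-\eps}$ along a sequence $\alpha\to\infty$ (Theorem \ref{thm:lower}). So the optimal exponent for intervals of length one is $n-2$. For the intervals of \cite{FS} it is $n-\frac32$, which equals $\frac n2$ only for $n=3$.

Section 2 defines $\nu_V$. Section 3 bounds the box dimension of the trapped set in $T^*X$ in terms of $\nu_V$. Section 4 states and proves the results on resonances.

\paragraph{Origin of the methods:}
Bounding resonances by the dimension of a trapped set is an idea of Sj\"ostrand \cite{Sj}. For Anosov flows, wave packets were used for this purpose in \cite{FT}, where the bound by the box dimension is discussed heuristically. Our covering argument is a two-sided version of those of Douady and Oesterl\'e \cite{DO} and Falconer \cite{Fa}. The lower bound starts from a perturbation of the Walsh model of Nonnenmacher and Zworski \cite{NZ}, in the spirit of the special alphabets of Dyatlov and Jin \cite{DJ}. To pass from this model to a flow we use complex parameters. This idea is due to Christiansen \cite{Ch} in potential scattering, and was applied to analytic maps by Bandtlow and Naud \cite{BN} and J\'ez\'equel \cite{Je}.

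\section{Anosov flows}

Let $X$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$, and let $\phi_t$ be the flow of a smooth vector field $V$ without zeros. We assume that it is \textbf{Anosov}: there are a continuous invariant splitting $TX=E_u\oplus E_s\oplus\R V$ and $C,\theta>0$ such that
\[
\|D\phi_t|_{E_s}\|+\|D\phi_{-t}|_{E_u}\|\le Ce^{-\theta t},\qquad t\ge0 .
\]
We write $d_u,d_s\ge1$ for the dimensions of $E_u,E_s$. Throughout, $C$ and $c$ are positive constants which may change from line to line.

Let $\mu$ be an ergodic invariant probability measure, and $h_\mu$ the entropy of $\phi_1$. List the \emph{absolute values} of the nonzero Lyapunov exponents, stable and unstable together and with multiplicity, as $\theta\le\chi_1\le\dots\le\chi_{n-1}$. For $0\le\nu<n-1$ put
\[
\chi^{(\nu)}(\mu):=\chi_1+\dots+\chi_j+(\nu-j)\chi_{j+1},\qquad j=\lfloor\nu\rfloor .
\]

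\begin{defn}
Let $\nu(\mu)$ be the solution of $\chi^{(\nu)}(\mu)=h_\mu$. The \textbf{Lyapunov dimension} of the flow is $\nu_V:=\sup_\mu\nu(\mu)$, the supremum being over ergodic measures.
\end{defn}

\begin{lem}\label{lem:nu}
The number $\nu(\mu)$ is well defined and $\nu_V\le n-2$. If $d_u,d_s\ge2$ then $\nu_V<n-2$.
\end{lem}

\begin{proof}
By Ruelle's inequality \cite{Ru2} for $\phi_1$ and $\phi_{-1}$, $h_\mu$ is at most the sum of the unstable $\chi_i$, and also at most the sum of the stable $\chi_i$. One of these two sums does not involve $\chi_{n-1}$, so $h_\mu\le\chi^{(n-2)}$. If $d_u,d_s\ge2$ this sum omits a second exponent, so $h_\mu\le\chi^{(n-2)}-\theta$. Finally $\nu\mapsto\chi^{(\nu)}$ is continuous and strictly increasing from $0$, with slope bounded uniformly in $\mu$.
\end{proof}

\section{Transfer operator and the dynamics lifted on $T^*X$}

\subsection{The trapped set}

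The transfer operator is $\hM_tu:=u\circ\phi_{-t}=e^{-it\hH}u$. The principal symbol of $\hH$ is $H_0(x,\xi)=\xi(V(x))$. Its Hamiltonian flow $M_t$ is the canonical lift of $\phi_t$, and preserves the energy shells $\Sigma_E:=H_0^{-1}(E)$. We have $\Sigma_0=E_u^*\oplus E_s^*$, where $E_\bullet^*$ is the annihilator of $E_\bullet\oplus\R V$. The flow $M_t$ contracts $E_s^*$ and expands $E_u^*$.

Let $\mathcal A$ be the continuous invariant one form with kernel $E_u\oplus E_s$ and $\mathcal A(V)=1$. The \textbf{trapped set} $K_E\subset\Sigma_E$ is the graph of $E\mathcal A$. With $\overline{\dim}$ denoting the upper box dimension, we put
\[
\nu_K:=\tfrac12\big(\overline{\dim}\,K_1-1\big).
\]

\subsection{Pseudo-orbits}

We embed $X$, and hence $T^*X\simeq TX$, in a Euclidean space, and write
\[
(x,\xi)\sim_r(x',\xi')\quad\text{if}\quad|x-x'|\le r\ \text{ and }\ |\xi-\xi'|\le r(1+|\xi|+|\xi'|).
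\]
For small $r$, and up to replacing $r$ by $Cr$, this relation is transitive, can be read in local coordinates, and is preserved by $M_t$ for $|t|\le2$. Also $M_t\rho\sim_{C|t|}\rho$ for small $t$.

\begin{lem}\label{lem:pseudo}
There are $C,c>0$ with the following property for small $r$. Let $\rho_k=(x_k,\xi_k)\in\Sigma_1$, $0\le k\le l$, satisfy $M_{t_k}\rho_k\sim_r\rho_{k+1}$ with $t_k\in[\frac14,\frac54]$. Then
\[
\dist(\rho_k,K_1)\le Cr+Ce^{-c\min(k,l-k)}(1+|\xi_0|+|\xi_l|).
\]
\end{lem}

\begin{proof}
Anosov flows have the Lipschitz shadowing property \cite{Pi,PPT}: there are $x'_k$, $t'_k$ with $x'_{k+1}=\phi_{t'_k}x'_k$ and $|x_k-x'_k|+|t_k-t'_k|\le Cr$. Choose $\rho'_k\in\Sigma_1$ above $x'_k$ with $\rho'_k\sim_{Cr}\rho_k$, by a translation in flow box coordinates. Then $M_{t'_k}\rho'_k\sim_{Cr}\rho'_{k+1}$, and these two points lie in the same fiber.

Write $\rho'_k=\mathcal A(x'_k)+\xi_k^s+\xi_k^u$ and $m_k=\max(|\xi^s_k|,|\xi^u_k|)$. We use adapted norms, in which $M_t|_{E_s^*}$ and $M_{-t}|_{E_u^*}$ have norm at most $\vartheta_0<1$ for $t\ge\frac15$. For $0<k<l$,
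\[
|\xi^s_k|\le\vartheta_0m_{k-1}+Cr(1+m_{k-1}),\qquad|\xi^u_k|\le\vartheta_0m_{k+1}+Cr(1+m_{k+1}).
\]
Thus $m_k\le\vartheta\max(m_{k-1},m_{k+1})+Cr$ with $\vartheta<1$. Iterating this inequality until an endpoint is reached, or indefinitely if none is, gives
$m_k\le\vartheta^{\min(k,l-k)}\max(m_0,m_l)+Cr/(1-\vartheta)$.
Finally $\dist(\rho_k,K_1)\le C(r+m_k)$.
\end{proof}

\subsection{Dimension of the trapped set}

\begin{prop}\label{prop:dim}
For every smooth Anosov flow, $\nu_K\le\nu_V$.
\end{prop}

\subsubsection{Proof of Proposition \ref{prop:dim}}

Fix $\nu\in(\nu_V,n-1)$ and $j=\lfloor\nu\rfloor$. We will cover $K_E$, for one small $E>0$, by $O(r^{-2\nu-1})$ balls of radius $r$. This suffices because $K_1$ is a dilate of $K_E$.

\paragraph{The linear cocycle.}
Let $E_u',E_s'$ be the dual bundles of $E_u,E_s$. On the orthogonal sums $N^s=E_s\oplus E_u'$ and $N^u=E_u\oplus E_s'$ consider
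\[
L^s_t=D\phi_t|_{E_s}\oplus(D\phi_t|_{E_u})^{-\top},\qquad L^u_t=D\phi_t|_{E_u}\oplus(D\phi_t|_{E_s})^{-\top}.
\]
The maps $L^s_t(x)$ and $L^u_t(x)^{-1}$ have the same singular values $\sigma_1(x,t)\ge\dots\ge\sigma_{n-1}(x,t)$. The function $\Phi_t:=\sigma_1\cdots\sigma_j\sigma_{j+1}^{\nu-j}$ is continuous, and submultiplicative along orbits because it is a geometric mean of $\|\wedge^jL^s_t\|$ and $\|\wedge^{j+1}L^s_t\|$.

We claim that there is $c>0$ such that for all large $T$, all $\delta>0$, $l\ge1$, and every set $\mathcal E\subset X$ which is $(lT,\delta)$-separated for the flow,
\begin{equation}\label{eq:pressure}
\sum_{x\in\mathcal E}\ \prod_{k=0}^{l-1}\Phi_T(\phi_{kT}x)\le C_{\delta,T}\,e^{-cTl}.
\end{equation}
Indeed, the functions $\mu\mapsto h_\mu+t^{-1}\int\log\Phi_t\,d\mu$ are upper semicontinuous on the compact set of invariant probability measures, since the flow is expansive. They decrease along $t=2^i$. By the Oseledets theorem their limit at an ergodic measure is $h_\mu-\chi^{(\nu)}(\mu)\le-\theta(\nu-\nu_V)$, and the same bound holds at every invariant measure by ergodic decomposition. By compactness one of these functions, say for $t=T_1$, is bounded above by some $-3c<0$.

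By the variational principle for flows \cite{FH}, $\psi:=T_1^{-1}\log\Phi_{T_1}$ has pressure at most $-3c$. Hence $\sum_{x\in\mathcal E}\exp\int_0^{lT}\psi(\phi_tx)\,dt\le C_\delta e^{-2cTl}$. Cutting $[0,T]$ at the points of $u+T_1\Z$ and averaging over $u\in[0,T_1]$ gives $\log\Phi_T(x)\le\int_0^T\psi(\phi_tx)\,dt+C_1$, with $C_1$ independent of $T$. So (\ref{eq:pressure}) holds for $T\ge C_1/c$.

We fix $T$ so large that also $\sigma_1(\cdot,T)\le\frac14$ and $C_ne^{-cT}\le\frac12$, where $C_n$ is the dimensional constant in (\ref{eq:records}) below.

\paragraph{Local maps.}
Near $x\in X$ use the flow box chart $(v,z)\mapsto\phi_z(\exp_xv)$, $v\in E_u(x)\oplus E_s(x)$. These charts are uniformly smooth. In the charts at $x$ and $\phi_Tx$, the map $\phi_T$ reads $(v,z)\mapsto(g_x(v),z+\tau_x(v))$, with $g_x(0)=0$ and $Dg_x(0)=D\phi_T|_{E_u\oplus E_s}$. A covector $\eta\,dv+E\,dz$ has the transversal coordinate $p=(v,\eta)\in N^s(x)\oplus N^u(x)$, on which $M_T$ acts by
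\[
F_x(v,\eta)=\big(g_x(v),\ Dg_x(v)^{-\top}(\eta-E\,d\tau_x(v))\big).
\]
Hence $DF_x=L^s_T\oplus L^u_T+O_T(|v|+|\eta|+E)$. On $K_E$ we have $|\eta|\le CE$. We use the norm $|p|=\max(|p^s|,|p^u|)$, and let $\eps_1:=\min_x\sigma_{n-1}(x,T)\le\frac14$. We can choose $E$ and $\delta$ so small that the points of $K_E$ above the $\delta$-ball around $x$ have their coordinate $p$ in a convex subset of $\{|p|\le\frac12\}$ on which $F_x-L^s_T\oplus L^u_T$ is $\eps_1$-Lipschitz.

\paragraph{Covering above a Bowen ball.}
Fix $x\in X$ and $k_\pm\ge1$. Put $x_k=\phi_{kT}x$, $s_k=\sigma_{j+1}(x_k,T)$ and
\[
r^-_k=\prod_{-k_-\le i<k}s_i\quad(k\le0),\qquad r^+_k=\prod_{k\le i<k_+}s_i\quad(k\ge0).
\]
Let $Z$ be the set of $\rho\in K_E$ whose base point stays $\delta$-close to the orbit of $x$ during $[-k_-T,k_+T]$. Let $p_k(\rho)$ be the transversal coordinate of $M_{kT}\rho$ at $x_k$, so that $p_{k+1}=F_{x_k}(p_k)$.

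We attach a finite record to each $\rho\in Z$. For $-k_-\le k<k_+$ let $m_{i,k}$ be the least integer larger than $2(n-1)\sigma_i(x_k,T)/s_k+1$.
\begin{itemize}
\item For $k<0$, expand $p^s_{k+1}$ in an orthonormal basis of principal axes of the image of the unit ball by $L^s_T(x_k)$. Multiply the $i$-th coordinate by $(n-1)/r^-_{k+1}$, and record its integer part modulo $m_{i,k}$.
\item For $k\ge0$, do the same with $p^u_k$, $L^u_T(x_k)^{-1}$ and $r_k^+$.
\end{itemize}
Since $\prod_i\max(1,\sigma_i/\sigma_{j+1})=\Phi_T\sigma_{j+1}^{-\nu}$, the number of possible records is at most
\begin{equation}\label{eq:records}
(r_0^-r_0^+)^{-\nu}\prod_{-k_-\le k<k_+}C_n\Phi_T(x_k).
\end{equation}

Suppose that $\rho,\rho'\in Z$ have the same record, and let $w_k=p_k(\rho)-p_k(\rho')$. We claim that
\begin{equation}\label{eq:diam}
|w_0|\le\max(r_0^-,r_0^+).
\end{equation}
If $|w_k^u|\ge|w^s_k|$, then $|w^u_{k+1}|\ge3|w_k|$ and $|w^s_{k+1}|\le\frac12|w_k|$, so the same inequality holds at $k+1$. There are therefore two cases.

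If $|w^u_0|<|w^s_0|$, then $|w_k|=|w^s_k|$ for all $k\le0$. We show by induction that $|w_k|\le r_k^-$. This is true for $k=-k_-$. If it is true for some $k<0$, the $i$-th coordinate of $w^s_{k+1}$ is at most $(\sigma_i+\eps_1)r^-_k\le2\sigma_ir^-_{k+1}/s_k$ in modulus. The two integer parts then differ by less than $m_{i,k}$, so they are equal. Thus each of the $n-1$ coordinates of $w^s_{k+1}$ is at most $r^-_{k+1}/(n-1)$, which completes the induction.

If $|w^u_0|\ge|w^s_0|$, then $|w_k|=|w_k^u|\le|w_{k+1}|$ for $k\ge0$. So $w^u_k$ is the image by $L^u_T(x_k)^{-1}$ of a vector of norm at most $2|w_{k+1}|$. The same induction, run downwards from $k_+$, gives $|w_k|\le r^+_k$. This proves (\ref{eq:diam}).

\paragraph{Counting.}
Given $r<1$ and $x\in X$, let $k_\pm(x)$ be the least integers for which $r_0^\pm\le r$. Then $r_0^\pm\ge\eps_1r$. In each level set of $(k_-,k_+)$ choose a maximal subset which is $\delta$-separated during $[-k_-T,k_+T]$. The associated sets $Z$ cover $K_E$. By (\ref{eq:records}) and (\ref{eq:pressure}) they split into at most
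\[
Cr^{-2\nu}\sum_{k_-,k_+}(C_ne^{-cT})^{k_-+k_+}\le Cr^{-2\nu}
\]
classes with constant record. By (\ref{eq:diam}), each class is covered by $O(1/r)$ balls of radius $r$, the factor $1/r$ accounting for the variable $z$. \qed

\section{Spectrum of resonances}

\subsection{Anisotropic Sobolev spaces}

We use the construction of \cite{FS} in the following form. Here $H^s$ is the usual Sobolev space.

\begin{prop}\label{prop:FS}
For every $\gamma>0$ there are an integer $s_0$, a Hilbert space $\cH$ with $H^{s_0}\subset\cH\subset H^{-s_0}$, and a pseudodifferential operator $Q$ of order $0$, bounded on $\cH$ and with $\mathrm{WF}(Q)\cap\Sigma_0=\emptyset$, such that:
\begin{enumerate}
\item $\hM_t$, $t\ge0$, is a strongly continuous semigroup on $\cH$. The spectrum of $\hH$ in $\Im\lambda>-\gamma$ consists of eigenvalues of finite multiplicity, which are the Ruelle resonances.
\item $\|e^{-it(\hH-iQ)}\|_{\cH\to\cH}\le e^{-\gamma t}$ for $t\ge0$.
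\end{enumerate}
\end{prop}

\begin{proof}
In \cite{FS}, $\cH=\widehat A^{-1}L^2$ for an invertible elliptic operator $\widehat A$ of variable order, and the statement on the spectrum is proved there. It is also shown that $\widehat P=\widehat A\hH\widehat A^{-1}$ and its adjoint have $C^\infty$ as a core and, in the proof of discreteness of the spectrum, that for a suitable escape function
\[
\Im(\widehat Pu|u)\le-(\gamma+1)\|u\|^2+((\widehat\chi_0+\widehat\chi_1)u|u),\qquad u\in C^\infty .
\]
The $\widehat\chi_i$ are self-adjoint, $\widehat\chi_0$ has order $0$ and wavefront set in a small cone around $\R\mathcal A$, and $\widehat\chi_1$ has negative order.

Let $\widehat S$ be the part of $\widehat\chi_1$ corresponding to eigenvalues larger than $1$. It has finite rank and a smooth kernel, and $\widehat\chi_1\le1+\widehat S$. With $Q=\widehat A^{-1}(\widehat\chi_0+\widehat S)\widehat A$, the Lumer--Phillips theorem gives the second statement. The operator $-i\hH$ then generates a semigroup by bounded perturbation, and this semigroup agrees with $\hM_t$ on $C^\infty$.
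\end{proof}

\subsection{Main results on the density of Ruelle resonances}

\begin{thm}\label{thm:upper}
\textbf{``Upper bound''.} For every smooth Anosov flow and all $\beta,\eps>0$,
\[
\cN_\beta([\alpha-1,\alpha+1])=O(|\alpha|^{\nu_K+\eps}),\qquad|\alpha|\to\infty,
\]
and $\nu_K\le\nu_V\le n-2$.
\end{thm}

\begin{thm}\label{thm:lower}
\textbf{``Lower bound''.} Let $n\ge4$ and $\eps>0$. There exist a smooth volume preserving Anosov flow on a compact manifold of dimension $n$, a number $\beta>0$ and a sequence $\alpha_j\to+\infty$ such that
\[
\cN_\beta([\alpha_j,2\alpha_j])\ge\alpha_j^{n-1-\eps}.
\]
\end{thm}

\begin{cor}\label{cor:opt}
\textbf{``Optimal exponent''.} Let $n\ge3$ and $0\le\sigma\le1$. The infimum of the numbers $\nu$ such that $\cN_\beta([\alpha,\alpha+\alpha^\sigma])=O(\alpha^\nu)$ for all smooth Anosov flows in dimension $n$ and all $\beta$ is $n-2+\sigma$. In particular, the bound $O(\alpha^{n/2})$ for intervals of length $\sqrt\alpha$ fails in every dimension $n\ge4$.
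\end{cor}

\begin{proof}
For the upper bound, sum Theorem \ref{thm:upper} over unit intervals. For the lower bound, cover $[\alpha_j,2\alpha_j]$ by $O(\alpha_j^{1-\sigma})$ intervals of length $\alpha_j^\sigma$ and use Theorem \ref{thm:lower}. For $n=3$ use instead the geodesic flow of a compact hyperbolic surface. Its resonances include the numbers $r_k-\frac i2$, where $\frac14+r_k^2$ runs over the large eigenvalues of the Laplacian \cite{DFG}, and Weyl's law applies.
\end{proof}

\paragraph{Remarks:}
\begin{itemize}
\item The exponent $n-2$ is smaller than that of \cite{FT} whenever $\beta_0<1/(n-2)$. For $n=3$ this means whenever $\beta_0<1$. When $E_u\oplus E_s$ is more regular, the exponent of \cite{FT} can be smaller than $\nu_V$. If $E_u\oplus E_s$ is Lipschitz then $\nu_K=(n-1)/2$.
\item If $d_u,d_s\ge2$, Lemma \ref{lem:nu} gives the bound $O(\alpha^{n-2-c})$, with $c>0$ depending on the flow.
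\item Our results determine exponents only. We do not know whether $\eps$ can be removed in Theorem \ref{thm:upper}, in particular for $n=3$. Nor do we know whether, for $n\ge4$, a single flow attains the exponent $n-2$.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:upper} for the upper bound}

The inequalities $\nu_K\le\nu_V\le n-2$ are Proposition \ref{prop:dim} and Lemma \ref{lem:nu}. The resonances are symmetric under $\lambda\mapsto-\bar\lambda$, so we let $\alpha\to+\infty$. Fix $\nu>\nu_K$ and a small $\delta>0$, and put
\[
h=1/\alpha,\qquad r=h^{1/2-\delta}.
\]

\subsubsection{Main idea of the proof}

Take $\varphi\in C_c^\infty((\frac12,1))$ with $\varphi\ge0$ and $\int\varphi=1$, and let
\[
B=B_\varphi:=\int\varphi(t)e^{i\alpha t}\hM_t\,dt .
\]
A resonance $\lambda$ with $|\Re\lambda-\alpha|\le1$ and $\Im\lambda>-\beta$ gives the eigenvalue $\int\varphi(t)e^{i(\alpha-\lambda)t}dt$ of $B$, whose real part is at least $e^{-\beta}\cos1\ge e^{-\beta-1}$. The operator $B$ moves wave packets along pseudo-orbits in $\Sigma_1$. By Lemma \ref{lem:pseudo}, a power $B^m$ with $m$ of order $\log\alpha$ essentially factors through the wave packets located near $K_1$. We count these wave packets and conclude with Weyl's inequality.

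Integration by parts in $t$ gives
\begin{equation}\label{eq:ibp}
B_\varphi(\hH-\alpha)=(\hH-\alpha)B_\varphi=B_{-i\varphi'}.
\end{equation}

\subsubsection{Wave packets}

Cover $X$ by finitely many flow boxes $U_a$, with coordinates $(y,z)\in\R^{n-1}\times(-\frac18,\frac18)$ in which $V=\partial_z$. Choose real $\psi_a\in C_c^\infty(U_a)$ with $\sum\psi_a^2=1$, and a real $\chi\in C_c^\infty((-1,1)^{n-1})$ with $\sum_{k\in\Z^{n-1}}\chi(\cdot-k)^2=1$. For an index $\iota=(a,y_\iota,\eta_\iota,\zeta_\iota)$ with $y_\iota,\eta_\iota\in\sqrt h\,\Z^{n-1}$ and $\zeta_\iota\in\Z$, put
\[
e_\iota(y,z)=(2\pi)^{-\frac n2}h^{-\frac{n-1}4}\,\psi_a(y,z)\,\chi\Big(\frac{y-y_\iota}{\sqrt h}\Big)e^{i\eta_\iota\cdot y/h+i\zeta_\iota z}.
\]
We keep only the indices with $e_\iota\ne0$. Let $\rho_\iota\in\Sigma_1$ be the covector $\eta_\iota\,dy+dz$ at the point $(y_\iota,0)$. Define $\cT u=(\int u\,\overline{e_\iota}\,dy\,dz)_\iota$ and $\cS(c_\iota)=\sum c_\iota e_\iota$. By Fourier series, $\cT:L^2\to\ell^2$ and $\cS:\ell^2\to L^2$ are bounded uniformly in $h$, and $\cS\cT=1$.

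Let $\Pi_0$ be the projector of $\ell^2$ on the indices with $|\eta_\iota|\le\alpha$. For the other indices, each integration by parts in $y$ gains a factor $\alpha^{-2}$ and loses at most $\alpha^{1/2}$. Thus for every integer $N\ge0$,
\begin{equation}\label{eq:sob}
\|(1-\Pi_0)\cT\|_{H^N\to\ell^2}+\|\cS(1-\Pi_0)\|_{\ell^2\to H^{-N}}\le C_N\alpha^{-3N/2}.
\end{equation}

We say that $\iota$ is \emph{on shell} if $|\zeta_\iota-\alpha|\le\alpha^\delta$. We write $\iota\to\iota'$ if both indices are on shell and $M_t\rho_\iota\sim_{Cr}\rho_{\iota'}$ for some $t\in[\frac14,\frac54]$, where $C$ is a large fixed constant.

\begin{lem}\label{lem:step}
Let $\bB=\cT B\cS$, and let $\bB_0$ be the matrix obtained from $\bB$ by keeping only the entries $(\iota',\iota)$ with $\iota\to\iota'$. Then $\|\bB-\bB_0\|_{\ell^2\to\ell^2}=O(\alpha^{-\infty})$.
\end{lem}

\begin{proof}
We have $\hH e_\iota=\zeta_\iota e_\iota+\tilde e_\iota$, where $\tilde e_\iota$ is defined like $e_\iota$ with $-i\partial_z\psi_a$ in place of $\psi_a$. By (\ref{eq:ibp}),
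$(\zeta_\iota-\alpha)B_\varphi e_\iota=B_{-i\varphi'}e_\iota-B_\varphi\tilde e_\iota$.
Iterating, we see that $B\cS\diag(\zeta_\iota-\alpha)^N$ is uniformly bounded from $\ell^2$ to $L^2$ for each $N$. In the same way $\diag(\zeta_\iota-\alpha)^N\cT B$ is uniformly bounded. So deleting the rows and columns which are not on shell changes $\bB$ by $O(\alpha^{-\infty})$.

Let $\iota,\iota'$ be on shell, and $w=1+|\eta_\iota|+|\eta_{\iota'}|$. The entry of $\bB$ is
\[
\int\varphi(t)e^{i\alpha t}\int(e_\iota\circ\phi_{-t})\,\overline{e_{\iota'}}\,dy'dz'\,dt .
\]
For fixed $t$ and $z'$ the phase is $\Theta/h$, with $\Theta=(\eta_\iota\cdot y+h\zeta_\iota z)\circ\phi_{-t}-\eta_{\iota'}\cdot y'$. Here $\partial_{y'}\Theta=\eta''-\eta_{\iota'}$, where $(\eta'',h\zeta_\iota)$ is the image by $M_t$ of the covector $(\eta_\iota,h\zeta_\iota)$ at $(y,z)=\phi_{-t}(y',z')$.

Suppose that $|\partial_{y'}\Theta|\le rw$ at some point of the support of the integrand. There $|y-y_\iota|$, $|y'-y_{\iota'}|$ and $|h\zeta_\iota-1|$ are $O(r)$. In a flow box $M_t$ is a translation in $z$, so $M_{t+z-z'}\rho_\iota\sim_{Cr}\rho_{\iota'}$, and $\iota\to\iota'$.

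Otherwise, in the variable $(y'-y_{\iota'})/\sqrt h$, the phase $\Theta/h$ has gradient at least $h^{-\delta}w$ and higher derivatives $O(w)$. The amplitude, including the Jacobian, has bounded support and bounded derivatives. By nonstationary phase the entry is $O((h^\delta/w)^N)$ for all $N$. These entries form a matrix of Hilbert--Schmidt norm $O(\alpha^{-\infty})$.
\end{proof}

\subsubsection{Approximation by operators of finite rank}

Apply Proposition \ref{prop:FS} with $\gamma=2\beta+8$, and put
\[
B_Q:=\int\varphi(t)e^{i\alpha t}e^{-it(\hH-iQ)}dt,\qquad G:=B-B_Q .
\]
On $\cH$ we have $\|B_Q\|\le e^{-\beta-4}$ and $\|B\|\le e^{C_B}$, with $C_B\ge0$ independent of $\alpha$.

\begin{lem}\label{lem:rank}
There is $L_0$ such that, for every $L$ and uniformly for $L_0\log\alpha\le l\le L\log\alpha$, the operator $GB^lG$ on $\cH$ is within $O(\alpha^{-\infty})$ of an operator of rank $O(\alpha^{\nu+2n\delta})$.
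\end{lem}

\begin{proof}
By Duhamel's formula, $G=\int_0^1\hM_sQY(s)\,ds=\int_0^1Y(s)Q\hM_s\,ds$, where
\[
Y(s)=\int_s^1\varphi(t)e^{i\alpha t}e^{-i(t-s)(\hH-iQ)}dt
\]
has norm at most $1$ on $\cH$. Since $\hH$ is elliptic on $\mathrm{WF}(Q)$, we can write $Q=\hH^kQ_k=Q_k'\hH^k$ modulo smoothing operators, with $Q_k,Q'_k$ of order $-k$. By (\ref{eq:ibp}), $B\hH^k=O(\alpha^k)$ on every Sobolev space. With $k=N+s_0$ this gives
\begin{equation}\label{eq:BG}
\|BG\|_{\cH\to H^N}+\|GB\|_{H^{-N}\to\cH}\le C_N\alpha^{N+s_0},\qquad N\ge0 .
\end{equation}
Now $GB^lG=(GB\cS)\,\bB^{l-2}\,(\cT BG)$. The outer factors are $O(\alpha^{s_0})$, and the powers of $\bB$ and $\bB_0$ up to $l$ are $O(\alpha^{CL})$. So (\ref{eq:sob}), (\ref{eq:BG}) and Lemma \ref{lem:step} give
\[
GB^lG=(GB\cS)\,\Pi_0\bB_0^{l-2}\Pi_0\,(\cT BG)+O(\alpha^{-\infty}).
\]
An entry of $\Pi_0\bB_0^{l-2}\Pi_0$ is a sum over chains $\iota_0\to\dots\to\iota_{l-2}$ whose endpoints satisfy $|\eta_\iota|\le\alpha$. If $L_0$ is large, Lemma \ref{lem:pseudo} shows that the middle index of such a chain satisfies $\dist(\rho_\iota,K_1)\le Cr$. The rank of $\Pi_0\bB_0^{l-2}\Pi_0$ is therefore at most the number of on shell indices with this property.

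For fixed $a$, attach to such a pair $(y_\iota,\eta_\iota)$ the set of points of $\Sigma_1$ with $(y,\eta)$ in the cube of side $\sqrt h$ centered at this pair and $|z|<\frac18$. These sets are disjoint and have volume at least $ch^{n-1}$. Since $K_1$ is invariant, they lie in its $C'r$-neighborhood in $\Sigma_1$. As $\dim\Sigma_1=2n-1$ and $\overline\dim\,K_1<2\nu+1$, this neighborhood has volume $O(r^{2n-2-2\nu})$. There are $O(\alpha^\delta)$ values of $\zeta_\iota$, so the rank is $O(\alpha^\delta h^{1-n}r^{2n-2-2\nu})=O(\alpha^{\nu+2n\delta})$.
\end{proof}

\subsubsection{End of the proof}

Let $l_0=L_0\log\alpha$ and $m=\lceil(C_B+\beta+4)l_0\rceil$. Sorting the terms of $(B_Q+G)^m$ by the first and last occurrence of $G$, we get
\[
B^m=B_Q^m+\sum_{j+k=m-1}B_Q^jGB_Q^k+\sum_{j+l+k=m-2}B_Q^j\,GB^lG\,B_Q^k .
\]
The first term, the first sum and the terms with $l<l_0$ have total norm at most
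\[
Cm^2e^{-(\beta+4)(m-l_0)+C_Bl_0}\le Cm^2e^{-(\beta+3)m}.
\]
Lemma \ref{lem:rank} applies to the other terms, and $m=O(\log\alpha)$. So for large $\alpha$, $B^m$ is within $e^{-(\beta+2)m}$ of an operator of rank at most $N_1=O(m^2\alpha^{\nu+2n\delta})$.

Let $N=\cN_\beta([\alpha-1,\alpha+1])$, and suppose $N>N_1$. The sum of the corresponding generalized eigenspaces is invariant under $B^m$. The determinant of $B^m$ on this space is at most the product of the $N$ largest singular values of $B^m$ (Weyl's inequality). Hence
\[
e^{-(\beta+1)mN}\le e^{C_BmN_1}\,e^{-(\beta+2)m(N-N_1)},
\]
that is $N\le(C_B+\beta+2)N_1$. Since $\nu>\nu_K$ and $\delta>0$ are arbitrary, Theorem \ref{thm:upper} follows. \qed

\subsection{Proof of Theorem \ref{thm:lower} for the lower bound}

Put $d=n-2\ge2$, and assume $\eps<1$.

\subsubsection{Main idea of the proof}

The flow is a suspension of an Anosov diffeomorphism of a torus of dimension $d+1$. The steps are the following.
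\begin{enumerate}
\item The diffeomorphism contains an affine horseshoe, near which the roof function is piecewise affine.
\item At suitable frequencies $\alpha$, the transfer operator of the horseshoe is a product of $d$ perturbed Walsh models. It has almost $\alpha^d$ eigenvalues bounded away from $0$, so its determinant is large.
\item By analyticity in auxiliary parameters, the determinant of the whole flow is large too, after a change of size $O(1/\alpha)$ in the roof function. Baire's theorem gives one roof function which works for infinitely many $\alpha$.
\item A large determinant must have many zeros, and these are resonances.
\end{enumerate}

\subsubsection{An Anosov diffeomorphism with an affine horseshoe}

For a large integer $N_0$, the polynomial $t\prod_{i=1}^d(t-iN_0)+(-1)^{d+1}$ has $d$ simple real roots larger than $1$, and one root in $(0,1)$. Let $A\in SL_{d+1}(\Z)$ be its companion matrix. Choose linear coordinates $(x,y)\in\R^d\times\R$ which diagonalize $A$, with $y$ the contracted one. The torus becomes $\mathbb T=\R^{d+1}/\Gamma$ for a lattice $\Gamma$, and we scale the coordinates so that $[-2,2]^{d+1}$ embeds in $\mathbb T$.

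Every large cube meets $\Gamma$. Applying a fixed power of $A$, we find $C_0$ such that for every $x\in\R^d$ there is $(\ell^u,\ell^s)\in\Gamma$ with $|\ell^u-x|\le C_0$ and $|\ell^s|\le\frac12$.

Let $\kappa$ be a large constant, depending only on $d$ and $C_0$. For a large integer $N$ write
\[
A^N=\diag(\Lambda,\Lambda_0),\qquad\Lambda=\diag(\Lambda_1,\dots,\Lambda_d),\qquad q_i=\lfloor\Lambda_i/2\kappa\rfloor .
\]
Then $\Lambda_0=(\Lambda_1\cdots\Lambda_d)^{-1}$. We fix $N$ so large that $q_i\ge2$, $\Lambda_0\le\frac14$ and
\[
\nu_0:=\sum_{i=1}^d\frac{\log q_i}{\log\Lambda_i}\ge d-\frac\eps2 .
\]
For $j\in J:=\prod_i\{0,\dots,q_i-1\}$ choose $(\ell^u_j,\ell^s_j)\in\Gamma$ with $|\ell^u_j-\kappa j|\le C_0$ and $|\ell^s_j|\le\frac12$. Consider the boxes
\[
R_j=\{|\Lambda x-\kappa j|_\infty\le1,\ |y|\le1\}\ \supset\ R_j'=\{|\Lambda x-\kappa j|_\infty\le\tfrac12,\ |y|\le\tfrac34\}.
\]
The $R_j$ are disjoint and lie in $\{|x|_\infty\le\frac12\}$.

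\begin{lem}\label{lem:f}
There is a smooth volume preserving Anosov diffeomorphism $f$ of $\mathbb T$ such that $f(x,y)=(\Lambda x-\kappa j,\ \Lambda_0y-\ell^s_j)$ on $R_j$ for every $j\in J$.
\end{lem}

\begin{proof}
For $w\in\R^d$, let $W_w$ be the divergence of the antisymmetric matrix $(w\otimes x-x\otimes w)/(d-1)$ multiplied by a fixed cutoff. With a suitable cutoff, $W_w$ is a divergence free vector field, supported in $\{|x|<\frac13\}$ and equal to $w$ on $\{|x|\le\frac16\}$. Put
\[
W(x)=\sum_jW_{w_j}(x/\kappa-j),\qquad w_j=\ell^u_j-\kappa j .
\]
Then $\|DW\|\le C/\kappa$. Take $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and let $\Psi_y$ be the time $\chi(y)$ map of $W$. The map $\Psi(x,y)=(\Lambda^{-1}\Psi_y(\Lambda x),y)$ preserves volume and is supported in $(-2,2)^{d+1}$, so it defines a diffeomorphism of $\mathbb T$. Let $f=A^N\circ\Psi$.

On $R_j$ we have $\Psi_y(\Lambda x)=\Lambda x+w_j$ if $\kappa>6(\sqrt d+C_0)$. Subtracting $(\ell^u_j,\ell^s_j)$ gives the formula for $f$. Everywhere, $Df$ preserves $\R^d\times\{0\}$ and expands it, because $\|D\Psi_y-1\|\le\frac12$ for large $\kappa$. On the quotient it acts by $\Lambda_0<1$. Hence $f$ is Anosov.
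\end{proof}

An orbit which stays in $\bigcup R_j$ stays in $\bigcup R'_j$, by the formula for $f$. The maps $x\mapsto\Lambda^{-1}(x+\kappa j)$ and $y\mapsto\Lambda_0y-\ell_j^s$ are contractions of $[-1,1]^d$ and $[-1,1]$. So the fixed points of $f^p$ whose orbits stay in $\bigcup R_j$ correspond bijectively to the $p$-periodic sequences in $J$.

Choose $a\in C^\infty(\mathbb T;[0,1])$ with $a=0$ on $\bigcup R'_j$ and $a=1$ outside $\bigcup R_j$. Choose a smooth function $\tau_0:\mathbb T\to(1,3)$ such that
\[
\tau_0(x,y)=2+\sum_{i=1}^d\frac{2\pi}{\kappa q_i}\,j_i\,(\Lambda_ix_i-\kappa j_i)\qquad\text{on }R'_j .
\]
This is possible for $\kappa>2\pi d$. Let $\mathcal R$ be the set of smooth $\tau:\mathbb T\to(1,3)$ such that $\tau-\tau_0$ is constant on $\bigcup R_j'$. With the $C^\infty$ topology it is a Baire space. For $\tau\in\mathcal R$, the suspension of $f$ with roof function $\tau$ is a smooth volume preserving Anosov flow in dimension $n$.

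\subsubsection{Dynamical determinants}

For $g\in C^\infty(\mathbb T;\C)$ put
\[
\mathrm{Tr}_p(g)=\sum_{f^px=x}\frac{g(x)g(fx)\cdots g(f^{p-1}x)}{|\det(1-Df^p(x))|},\qquad D(zg)=\exp\Big(-\sum_{p\ge1}\frac{z^p}p\mathrm{Tr}_p(g)\Big).
\]
Since $|\mathrm{Tr}_p(g)|\le(C\|g\|_\infty)^p$, there is $c_0>0$ such that the series converges uniformly and
\begin{equation}\label{eq:small}
\tfrac12\le|D(g)|\le2\qquad\text{for }\|g\|_\infty\le c_0 .
\end{equation}
For a smooth transitive Anosov diffeomorphism, such as $f$, and any smooth complex weight $g$, the function $z\mapsto D(zg)$ is entire (\cite{Ki}, \cite[Theorem 1.5]{BT}). By Hartogs' lemma, if $g$ depends in an entire way on finitely many parameters, then $D(g)$ is an entire function of these parameters. The determinant of the flow with roof function $\tau$ is $D_\tau(\lambda):=D(e^{i\lambda\tau})$.

\subsubsection{The spectrum of the horseshoe}

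We first treat one coordinate. In the next lemma $\Lambda$ is a number, and $\gamma_j(x)=(x+\kappa j)/\Lambda$ for $0\le j<q$.

\begin{lem}\label{lem:walsh}
Let $\kappa$ be larger than an absolute constant, $\Lambda\ge2\kappa q$ and $b=2\pi/(\kappa q)$. Suppose that $\alpha=(1+\eta)\Lambda^m$, with an integer $m\ge1$ and $|\eta|\le1/(\kappa q^2)$. Then there is a trace class operator $\cL$ which has $q^m$ eigenvalues of modulus larger than $\sqrt q/2$, and such that for all $p\ge1$
\begin{equation}\label{eq:trace}
\tr\cL^p=\frac1{1-\Lambda^{-p}}\sum_{(j_k)}\exp\Big(i\alpha b\sum_{k=1}^pj_kx_{k+1}\Big).
\end{equation}
The sum is over $p$-periodic sequences in $\{0,\dots,q-1\}$, and $(x_k)$ is the periodic solution of $x_k=\gamma_{j_k}(x_{k+1})$.
\end{lem}

\begin{proof}
Consider the Hardy space of functions $u(x)=\sum_{k\ge0}u^{(k)}(x/\sqrt\kappa)^k$ with values in $\C^{q^m}$, with $\|u\|^2=\sum|u^{(k)}|^2$. Components are indexed by words of length $m$. Let
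\[
(\cL u)_{j_1\dots j_m}(x)=\sum_{j_0}\exp\big(i\alpha b\,j_0\,\gamma_{j_1}\circ\dots\circ\gamma_{j_m}(x)\big)\,u_{j_0\dots j_{m-1}}(\gamma_{j_m}(x)).
\]
Each $\gamma_j$ maps the disc $|x|\le\sqrt\kappa$ into the unit disc, so $\cL$ is of trace class. The diagonal blocks of $\cL^p$ give one weighted composition operator for each $p$-periodic sequence. Its trace is the weight at the fixed point divided by $1-\Lambda^{-p}$. This proves (\ref{eq:trace}).

Since $\gamma_{j_1}\circ\dots\circ\gamma_{j_m}(x)=\kappa\sum_{k=1}^mj_k\Lambda^{-k}+\Lambda^{-m}x$, the phase in $\cL$ equals
\[
\omega(j_0,\dots,j_{m-1})+2\pi(1+\eta)\frac{j_0j_m}q+2\pi(1+\eta)\frac{j_0x}{\kappa q},
\]
with $\omega$ real. For real $s$ define a matrix $W_s$ by
\[
(W_sv)_{j_1\dots j_m}=\sum_{j_0}e^{2\pi i(1+s)j_0j_m/q}\,e^{i\omega(j_0,\dots,j_{m-1})}\,v_{j_0\dots j_{m-1}}.
\]
For fixed $j_1,\dots,j_{m-1}$, $W_0$ is the discrete Fourier matrix times a diagonal unitary matrix. So $W_0/\sqrt q$ is unitary, and $\|W_\eta-W_0\|\le2\pi q^2|\eta|\le2\pi/\kappa$. Now
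\[
\cL u(x)=\sum_{k\ge0}\Delta(x)^k\,W_\eta\,E(x)\,u^{(k)},
\]
with $\Delta(x)=\diag(\gamma_{j_m}(x)/\sqrt\kappa)$ and $E(x)=\diag(e^{2\pi i(1+\eta)j_0x/(\kappa q)})$. For $|x|\le\sqrt\kappa$ we have $\|\Delta(x)\|\le\kappa^{-1/2}$ and $\|E(x)-1\|\le C\kappa^{-1/2}$. Therefore
\[
\|\cL-\cL_0\|\le C\sqrt{q/\kappa},\qquad\text{where }\cL_0u:=W_0u^{(0)},
\]
with an absolute constant $C$. The operator $\cL_0$ is normal. Its spectrum consists of $0$ and of $q^m$ eigenvalues of modulus $\sqrt q$. If $C/\sqrt\kappa<\frac12$, the circle $|z|=\sqrt q/2$ stays in the resolvent set along the segment from $\cL_0$ to $\cL$. So the number of eigenvalues outside this circle does not change.
\end{proof}

Let $\eta_0=\min_i1/(\kappa q_i^2)$. We call $\alpha_*$ \emph{admissible} if $\dist(\log\alpha_*,\Z\log\Lambda_i)\le\eta_0/4$ for all $i$. By Dirichlet's approximation theorem there are arbitrarily large admissible numbers. We put $I(\alpha_*)=\Z\cap[\alpha_*,(1+\eta_0/4)\alpha_*]$.

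\begin{cor}\label{cor:horseshoe}
There are $c,R_0>0$ such that for $\tau\in\mathcal R$, large admissible $\alpha_*$ and $\alpha\in I(\alpha_*)$,
\[
\max_{|z|=R_0}\big|D\big(z(1-a)e^{i\alpha\tau}\big)\big|\ge\exp(c\alpha^{\nu_0}).
\]
\end{cor}

\begin{proof}
For each $i$, Lemma \ref{lem:walsh} applies to $(\Lambda_i,q_i)$ with some integer $m_i$, and gives an operator $\cL_i$. The weight $1-a$ selects exactly the periodic orbits of the horseshoe, where $|\det(1-Df^p)|=(1-\Lambda_0^p)\prod_i(\Lambda_i^p-1)$. Let $c_\tau$ be the value of $2+\tau-\tau_0$ there. By (\ref{eq:trace}), $\mathrm{Tr}_p((1-a)e^{i\alpha\tau})=\tr\mathcal K^p$, with the trace class operator
\[
\mathcal K=e^{i\alpha c_\tau}\Lambda_0\,\diag(\Lambda_0^k)_{k\ge0}\otimes\cL_1\otimes\dots\otimes\cL_d .
\]
So the function in the statement is $\det(1-z\mathcal K)$. It equals $1$ at $z=0$, and has at least $\prod q_i^{m_i}\ge c\alpha^{\nu_0}$ zeros in the disc of radius $\Lambda_0^{-1}\prod(2/\sqrt{q_i})$. Apply Jensen's formula on the circle whose radius $R_0$ is $e$ times larger.
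\end{proof}

\subsubsection{From the horseshoe to the flow}

For constants $\beta_1\ge2$ and $c_1,C_1>0$, write
\[
\lambda_\alpha=\alpha+i\beta_1,\qquad D_\tau(\lambda_\alpha+\zeta)=\sum_kb_k\zeta^k .
\]
We say that $\tau$ is \emph{rich at $\alpha$} if $|b_k|>e^{-C_1k}$ for some $k\ge c_1\alpha^{\nu_0}$. We will have $e^{1-\beta_1}\le c_0$. Then (\ref{eq:small}) applies for $|\zeta|\le1$, and each $b_k$ depends continuously on $\tau\in\mathcal R$. So being rich at $\alpha$ is an open condition.

\begin{lem}\label{lem:rich}
The constants $\beta_1,c_1,C_1$ can be chosen so that some $\tau\in\mathcal R$ has the following property. For arbitrarily large admissible $\alpha_*$, it is rich at a quarter at least of the points of $I(\alpha_*)$.
\end{lem}

\begin{proof}
Let $\tau\in\mathcal R$, let $\alpha_*$ be large and admissible, and let $\alpha\in I(\alpha_*)$. The constants below depend on none of these. We use Lemma \ref{lem:transfer} of the appendix twice.

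\emph{Removing the zeros of the weight.} Let
\[
F(\zeta,t)=D\big(\tfrac13c_0\zeta\,(1-ta/2)\,e^{i\alpha\tau}\big).
\]
By (\ref{eq:small}), $|F|\le2$ for $|\zeta|\le1$ and $|t|\le4$. By Corollary \ref{cor:horseshoe}, $|F(\zeta_0,2)|\ge\exp(c\alpha^{\nu_0})$ for some bounded $\zeta_0$. For $t\in[0,1]$ let $\psi_t=\log(1-ta/2)$. It is a smooth real function with $|\psi_t|<1$, which vanishes on $\bigcup R'_j$. Lemma \ref{lem:transfer} and Cauchy's inequality give a constant $R_1$ and a set of $t\in[0,1]$, of measure at least $\frac12$, for which
\begin{equation}\label{eq:zt}
\big|D\big(z_te^{\psi_t}e^{i\alpha\tau}\big)\big|\ge\exp(c\alpha^{\nu_0})\qquad\text{for some }z_t\text{ with }|z_t|=R_1 .
\end{equation}

\emph{Absorbing the weight in the roof function.} For such $t$, and for $p\in\C^2$, put
\[
\tau_{t,p}=\tau+\frac{p_1+p_2\psi_t}{\alpha_*},\qquad F(\zeta,p)=D\big(e^{i(\lambda_\alpha+\zeta)\tau_{t,p}}\big).
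\]
At $\zeta_0=-i\beta_1$ and $p_0=-i\frac{\alpha_*}\alpha(\log z_t,1)$, $F$ takes the value in (\ref{eq:zt}). We have $|p_0|_\infty\le R:=|\log R_1|+\pi+1$. For $|\zeta|\le1$, $|p|_\infty\le2R$ and large $\alpha_*$, the weight has modulus at most $e^{1-\beta_1+8R}$. We fix $\beta_1\ge2$ so that this is at most $c_0$. Then $|F|\le2$ there, and Lemma \ref{lem:transfer} provides $c_1,C_1$ such that $\tau_{t,p}$ is rich at $\alpha$ for a set of $p\in[0,1]^2$ of measure at least $\frac12$.

\emph{Conclusion.} The functions $\tau_{t,p}$, $(t,p)\in[0,1]^3$, do not depend on $\alpha$. They belong to $\mathcal R$ for large $\alpha_*$, and $\tau_{t,p}-\tau=O(1/\alpha_*)$ in $C^\infty$. For each $\alpha\in I(\alpha_*)$, the open set of $(t,p)$ for which $\tau_{t,p}$ is rich at $\alpha$ has measure at least $\frac14$. Summing over $\alpha$, we find one $\tau_{t,p}$ which is rich at a quarter at least of $I(\alpha_*)$.

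Therefore, for each integer $l$, the set of roof functions having this property for some admissible $\alpha_*\ge l$ is dense in $\mathcal R$. It is also open, and Baire's theorem concludes the proof.
\end{proof}

\subsubsection{From the determinant to the resonances}

Fix $\tau$ as in Lemma \ref{lem:rich}, and let $\lambda_j$ be the resonances of the suspension flow. They satisfy $\Im\lambda_j\le0$.

We use the local trace formula of Jin and Zworski \cite[Theorem 1]{JZ}, with the correction of Jin and Tao \cite[Theorem 1]{JT}. For every $\beta>0$ there is a tempered distribution $F_\beta$, supported in $[0,\infty)$, such that in $\mathcal D'((0,\infty))$
\begin{equation}\label{eq:JZ}
\sum_{\Im\lambda_j>-\beta}e^{-i\lambda_jt}+F_\beta(t)=\sum_\gamma\frac{T^\sharp_\gamma\,\delta(t-T_\gamma)}{|\det(1-\mathcal P_\gamma)|}.
\end{equation}
Its Fourier transform is holomorphic in $\Im\lambda<\beta$, and is $O(\langle\lambda\rangle^{2n+2})$ in $\Im\lambda<\beta-1$. Here $\gamma$ runs over the closed orbits, with period $T_\gamma$, primitive period $T_\gamma^\sharp$ and linearized Poincar\'e map $\mathcal P_\gamma$. What matters for us is that the exponent $2n+2$ does not depend on $\beta$.

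\begin{lem}\label{lem:zeros}
Let $0<\nu_1<\nu_0$. There is $R$ such that, if $\alpha$ is large and $\tau$ is rich at $\alpha$, the disc $|\lambda-\lambda_\alpha|<2R$ contains at least $\alpha^{\nu_1}$ resonances.
\end{lem}

\begin{proof}
Let $R>R_2:=e^{C_1+1}$ and $\beta=2R+2$. Take a smooth function $\chi$ which vanishes near $(-\infty,0]$ and equals $1$ on $[1,\infty)$, and pair (\ref{eq:JZ}) with $\chi(t)e^{i\lambda t}$ for $\Im\lambda\gg1$. All periods are larger than $1$, so the right side gives $iD'_\tau/D_\tau$. Hence
\[
\frac{D_\tau'}{D_\tau}(\lambda)=\sum_{\Im\lambda_j>-\beta}\frac{\int\chi'(t)e^{i(\lambda-\lambda_j)t}dt}{\lambda-\lambda_j}-i\widehat F_\beta(-\lambda)+i\langle F_\beta,\chi_1e^{i\lambda t}\rangle,
\]
where $\chi_1\in C_c^\infty(\R)$ equals $1-\chi$ near $[0,\infty)$. In horizontal strips, the numerators decay rapidly in $\Re(\lambda-\lambda_j)$ and equal $1$ at $\lambda=\lambda_j$, and the last term is $O(\langle\lambda\rangle^{2n+2})$ by Parseval's formula. By Theorem \ref{thm:upper} the sum converges, and the identity extends to $\Im\lambda>-\beta$. It follows that
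\[
g(\lambda):=\frac{D'_\tau}{D_\tau}(\lambda)-\sum_{|\lambda_j-\lambda_\alpha|<2R}\frac1{\lambda-\lambda_j}
\]
is holomorphic and $O_R(\alpha^{2n+2})$ for $|\lambda-\lambda_\alpha|\le R$.

Suppose that the last sum has fewer than $\alpha^{\nu_1}$ terms. By (\ref{eq:small}), $D'_\tau/D_\tau$ is bounded for $|\lambda-\lambda_\alpha|\le\frac12$, so $g=O(\alpha^{\nu_1})$ there. By the three circles theorem, $g=O_R(\alpha^{\nu_2})$ for $|\lambda-\lambda_\alpha|\le R_2$, where
\[
\nu_2=(1-\vartheta)\nu_1+\vartheta(2n+2),\qquad\vartheta=\frac{\log2R_2}{\log2R}.
\]
We fix $R$ so large that $\nu_2<\nu_0$. Since
\[
D_\tau(\lambda)=D_\tau(\lambda_\alpha)\prod_{|\lambda_j-\lambda_\alpha|<2R}\frac{\lambda-\lambda_j}{\lambda_\alpha-\lambda_j}\ \exp\int_{\lambda_\alpha}^\lambda g
\]
and $|\lambda_\alpha-\lambda_j|\ge2$, we get $\log|D_\tau|\le C\alpha^{\nu_2}$ on the circle $|\lambda-\lambda_\alpha|=R_2$. But if $\tau$ is rich at $\alpha$, Cauchy's inequality shows that the maximum of $\log|D_\tau|$ on this circle is at least $\log(|b_k|R_2^k)\ge k\ge c_1\alpha^{\nu_0}$. This is a contradiction for large $\alpha$.
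\end{proof}

Take $\nu_1=\nu_0-\eps/4$, and let $\alpha_*$ run through a sequence given by Lemma \ref{lem:rich}. There are at least $c\alpha_*$ integers $\alpha\in I(\alpha_*)$ at which $\tau$ is rich. A resonance lies in at most $4R+1$ of the corresponding discs of Lemma \ref{lem:zeros}. For large $\alpha_*$ these discs lie in the region $\frac34\alpha_*\le\Re\lambda\le\frac32\alpha_*$, $\Im\lambda>-2R$. Hence
\[
\cN_{2R}\big([\tfrac34\alpha_*,\tfrac32\alpha_*]\big)\ge c\,\alpha_*^{1+\nu_1}\ge c\,\alpha_*^{n-1-3\eps/4}.
\]
This proves Theorem \ref{thm:lower}, with $\alpha_j=\frac34\alpha_*$. \qed

\appendix

\section{A result on holomorphic functions}

\begin{lem}\label{lem:transfer}
Let $m\in\{1,2\}$ and $R,R'\ge1$. There are $c,C>0$ with the following property. Let $F(\zeta,p)=\sum_kb_k(p)\zeta^k$ be entire on $\C\times\C^m$, with $|F|\le2$ for $|\zeta|\le1$, $|p|_\infty\le2R$. Suppose that $|F(\zeta_0,p_0)|\ge e^N$ for some $|\zeta_0|\le R'$, $|p_0|_\infty\le R$ and $N\ge C$. Then there is $k\ge cN$ such that the set $\{p\in[0,1]^m:\ |b_k(p)|>e^{-Ck}\}$ has measure at least $\frac12$.
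\end{lem}

\begin{proof}
We first recall a standard inequality. If $b$ is holomorphic in the disc $|p|<2R$, with $|b|\le1$, and $|p_0|\le R$, then
\begin{equation}\label{eq:harnack}
\int_0^1\log\frac1{|b(p)|}\,dp\le C_R\log\frac1{|b(p_0)|}.
\end{equation}
To see this, write $b$ as a Blaschke product times a function without zeros, also bounded by $1$. For the latter, (\ref{eq:harnack}) is Harnack's inequality. For the Blaschke factor with zero $w$, the integral is at most $C(2R-|w|)$, and the logarithm on the right is at least $c(2R-|w|)$. Applying (\ref{eq:harnack}) in each variable gives the same inequality on the bidisc, with $[0,1]^2$ and $C_R^2$.

By Cauchy's inequality, $|b_k|\le2$ for $|p|_\infty\le2R$. If $c$ is small and $N$ is large, the terms with $k<cN$ contribute at most $e^N/2$ to $F(\zeta_0,p_0)$. So some $k\ge cN$ satisfies $|b_k(p_0)|\ge(2R')^{-k}$, since otherwise the remaining terms would contribute at most $2$. By (\ref{eq:harnack}), $\int_{[0,1]^m}\log(2/|b_k|)\le C'k$. Markov's inequality concludes the proof.
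\end{proof}

\end{document}
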